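\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[Unirationality is Undecidable]{Unirationality is Undecidable in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every prime $p$, no algorithm decides whether a variety over $\Fbar$ is unirational, whether it is uniruled, or whether it contains a rational curve.
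To a system of Hermitian forms over the global field $\Fp(\sigma)$ we attach Artin--Schreier covers of affine space.
If the forms have a regular common zero, then these covers are unirational, by a lemma of Chapman, Florence and McKinnie.
If the forms have no common zero, then an explicit one among the covers contains no curve of genus at most a prescribed bound.
It also follows that the geometric form of Hilbert's tenth problem, which asks for nonconstant solutions of equations with constant coefficients, is undecidable over every function field of positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Castelnuovo and Enriques, a few numerical invariants of a complex surface determine whether it is unirational or uniruled.
In characteristic $p$ these criteria break down, and there are unirational surfaces of general type \cite{Shi74}.
In \cite{Shi77}, Shioda proposed supersingularity as a replacement for simply connected surfaces. Church \cite{Chu25} recently gave a counterexample, using symmetric differentials on product-quotient surfaces.
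We show that when all dimensions are allowed, there is no computable criterion at all: no algorithm decides whether a variety over $\Fbar$ is unirational, whether it is uniruled, or whether it contains a rational curve (Corollary \ref{birational}).
This follows from Theorem \ref{main}, by which an algorithm cannot even tell the unirational varieties from those that contain no curve of genus at most $g$.

The question about rational curves is known as the geometric form of Hilbert's tenth problem (see \cite{PZ00} and \cite{Tyr19}).
The usual form is undecidable over $\Fp(t)$ by Pheidas \cite{Phe91} and Videla \cite{Vid94}, and Eisentr\"ager and Shlapentokh \cite{ES17} extended this to all function fields of characteristic $p$ that do not contain $\Fbar$.
These theorems allow nonconstant coefficients. They therefore concern the sections of a given fibration, and leave aside all the other curves on its total space.
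In the geometric form the coefficients are constant, and one asks for a nonconstant solution.
Pheidas and Zahidi \cite{PZ99} proved undecidability in this setting for polynomial rings, and Tyrrell \cite{Tyr19} obtained it for $\Fp(t)$ at the cost of one universal quantifier.
We prove it for every function field over every field $k$ of characteristic $p$ (Corollary \ref{geometric}).
The case that governs rational curves is that of an algebraically closed $k$. For finite $k$ see also the recent preprint \cite{Ex26}; we claim no priority in that case.

Our construction grows out of an idea of Chapman, Florence and McKinnie \cite{CFM23}.
In order to turn a common inseparable splitting field of symbol algebras into a cyclic one, they solve many Artin--Schreier congruences at once with a single unknown, using the $\Fp$-independence of its multipliers.
Read geometrically, their lemma parametrizes an Artin--Schreier cover of $\Aff^n$ whose equations become linear along one additive direction.
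We consider covers for which these directions are the common zeros of a system of Hermitian forms over $\Fp(\sigma)$, where $\sigma$ is the Frobenius operator (Section \ref{sec:iso}).
The main step is the converse, Theorem \ref{genus}: if there is no such direction, then the cover has no curves of small genus.
The geometry of the cover thus reflects a diophantine problem over a global field, and in Sections \ref{sec:forms} and \ref{sec:undec} we apply the theorem of Pheidas and Videla to that problem.

\section{Preliminaries}

We fix a prime $p$, which may be $2$. Let $\sigma$ be an indeterminate, and put
$$A=\Fp[\sigma],\qquad \Lambda=\Fp[\sigma,\sigma^{-1}],\qquad E=\Fp(\sigma).$$
Let $f\mapsto f^*$ be the automorphism of $E$ with $\sigma^*=\sigma^{-1}$.
Its fixed field is $F=\Fp(T)$, where $T=\sigma+\sigma^{-1}$, and we write $\Tr(f)=f+f^*$.
The elements $T_e=\sigma^e+\sigma^{-e}$, $e\geq 1$, lie in $F$ and are $\Fp$-independent.

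For a matrix $G$ over $E$, let $G^\dagger$ be its conjugate transpose.
A square matrix $H$ is Hermitian if $H^\dagger=H$.
By a \emph{Hermitian system} in $n$ variables we mean a nonempty sequence $\HH=(H_1,\dots,H_m)$ of Hermitian $n\times n$ matrices over $\Lambda$ that are linearly independent over $F$.
A \emph{zero} of $\HH$ is a nonzero column $v\in E^n$ with $v^\dagger H_jv=0$ for all $j$.
It is \emph{regular} if $H_1v,\dots,H_mv$ are linearly independent over $F$.
Both notions are invariant under scaling $v$ by $E^\times$, so we may always take $v\in A^n$.

Let $R$ be a domain of characteristic $p$, with perfect closure $R^\perf$.
The rule $\sigma a=a^p$ makes $R$ an $A$-module and $R^\perf$ a $\Lambda$-module.
Note that algebraically independent elements of $R$ are linearly independent over $\Lambda$.
We put $\wp=\sigma-1$, and write $a\equiv b$ when $a-b\in\wp(R^\perf)$.
For two columns of the same length we put $\langle x,y\rangle=\sum x_iy_i$.
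The second part of the next lemma is the basic property of Ore's adjoint (see \cite{Ore33} and \cite[Section 1.7]{Gos96}).

\begin{lem}\label{basic}
\
\begin{enumerate}
\item $R\cap\wp(R^\perf)=\wp(R)$.
\item If $G$ is a matrix over $\Lambda$ and $x,y$ are columns over $R^\perf$ of the appropriate lengths, then $\langle x,Gy\rangle\equiv\langle G^\dagger x,y\rangle$.
\item If $L$ is a field of characteristic $p$, $z$ is an indeterminate, $a\in L^\times$ and $b\in L$, then $az+b\not\equiv 0$ in $L(z)^\perf$.
\end{enumerate}
\end{lem}

\begin{proof}
If $w^p-w=a\in R$ and $w^{p^i}\in R$, then $w=w^{p^i}-(a+a^p+\dots+a^{p^{i-1}})\in R$. This gives (1).
Part (2) follows from $a\cdot\sigma^ib=\sigma^i((\sigma^{-i}a)\cdot b)\equiv(\sigma^{-i}a)\cdot b$.
Part (3) follows from (1), because an element of $\wp(L(z))$ cannot have a simple pole.
\end{proof}

A Hermitian matrix $H$ over $\Lambda$ has a unique decomposition $H=H^0+H^++(H^+)^\dagger$, where $H^0$ has entries in $\Fp$ and $H^+$ has entries in $\sigma A$.
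For $e\geq1$ we define a polynomial $P_{H,e}\in\Fp[x_1,\dots,x_n]$ by
\begin{equation}\label{defP}
P_{H,e}(x)=\langle x,\sigma^e(H^0+H^+)x\rangle+\langle H^+x,\sigma^ex\rangle.
\end{equation}

\begin{lem}\label{expand}
Let $G$ be an $n\times r$ matrix over $\Lambda$, and let $x$ and $y$ be columns over $R^\perf$ of lengths $n$ and $r$. Then
$$P_{H,e}(x+Gy)\equiv P_{H,e}(x)+\langle y,T_eG^\dagger Hx\rangle+P_{G^\dagger HG,e}(y).$$
\end{lem}

\begin{proof}
By Lemma \ref{basic}(2), $P_{H,e}(x)\equiv\langle x,\sigma^eHx\rangle$.
Substitute $x+Gy$ for $x$ and expand. By the same lemma, the two mixed terms are congruent to $\langle y,\sigma^{e}G^\dagger Hx\rangle$ and $\langle y,\sigma^{-e}G^\dagger Hx\rangle$, and the last term is congruent to $\langle y,\sigma^eG^\dagger HGy\rangle$.
\end{proof}

For a Hermitian system $\HH$ and an integer $N\geq1$, let $X_N(\HH)\subseteq\Aff^{n+mN}$ be the $\Fp$-scheme defined by
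$$w_{j,e}^p-w_{j,e}=P_{H_j,e}(x_1,\dots,x_n),\qquad 1\leq j\leq m,\quad 1\leq e\leq N.$$
It is finite \'etale over $\Aff^n$, hence smooth of dimension $n$.
By Lemma \ref{basic}(1), a column $x\in R^n$ lifts to an $R$-point of $X_N(\HH)$ if and only if $P_{H_j,e}(x)\equiv0$ for all $j$ and $e$.
For $n=1$, these are fibre products of the curves of van der Geer and van der Vlugt \cite{GV92}.

\begin{lem}\label{integral}
The scheme $X_N(\HH)$ is geometrically integral.
\end{lem}

\begin{proof}
By Artin--Schreier theory, it is enough to show that no nontrivial combination $\Psi=\sum a_{j,e}P_{H_j,e}$ with $a_{j,e}\in\Fp$ lies in $\wp(\Fbar(x))$.
Suppose that one does. As $\Fbar[x]$ is integrally closed, $\Psi\in\wp(\Fbar[x])$, so $\Psi\equiv0$ after any substitution.
The matrix $B=\sum a_{j,e}T_eH_j$ is nonzero, because the $H_j$ are $F$-independent and the $T_e$ are $\Fp$-independent.
Choose a standard basis vector $v$ with $v^\dagger B\neq0$. Then $a=v^\dagger Bx$ is a nonzero element of $L=\Fbar(x)^\perf$.
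By Lemma \ref{expand}, in $L(z)^\perf$ we have
$$0\equiv\Psi(x+vz)-\Psi(x)-\Psi(vz)\equiv az,$$
contrary to Lemma \ref{basic}(3).
\end{proof}

A variety $X$ over a field $k$ is unirational if there is a dominant rational map from an affine space over $k$ to $X$.
For algebraically closed $k$, it is uniruled if there are a variety $Y$ and a dominant rational map $Y\times\PP^1\dashrightarrow X$ that is nonconstant on the general fibre $\PP^1$.
These maps need not be separable (see \cite[Chapter IV]{Kol96}).
A curve in $X$ is an integral closed subscheme of dimension one. Its genus is the genus of its function field, and it is rational if that genus is $0$.

\section{Isotropic Forms and Parametrizations}\label{sec:iso}

The following is the lemma of Chapman, Florence and McKinnie in the case of a perfect field. We recall their elimination argument, which is short in this case.

\begin{lem}[{\cite[Lemma 4.5]{CFM23}}]\label{CFM}
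Let $L$ be a perfect field of characteristic $p$, let $r_0,\dots,r_s\in L$ be $\Fp$-independent, and let $\psi_0,\dots,\psi_s\in L$.
Then the congruences $r_i\pi\equiv\psi_i$, $0\leq i\leq s$, have a common solution $\pi\in L$.
\end{lem}

\begin{proof}
After rescaling $\pi$ we may assume $r_0=1$.
The first congruence holds for $\pi=\psi_0+\wp(\pi')$ with any $\pi'\in L$, and the others become $(r_i^{1/p}-r_i)\pi'\equiv\psi_i-r_i\psi_0$.
The additive map $r\mapsto r^{1/p}-r$ has kernel $\Fp r_0$, so the $s$ new multipliers are $\Fp$-independent, and we conclude by induction.
\end{proof}

\begin{thm}\label{param}
Let $\HH$ be a Hermitian system with a zero $v$, let $N\geq 1$, and put $X=X_N(\HH)$.
\begin{enumerate}
\item There is a nonconstant morphism $\Aff^1\to X$ over $\Fp$.
\item $X$ is uniruled over $\Fbar$.
\item If $v$ is regular, then $X$ is unirational over $\Fp$.
\end{enumerate}
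\end{thm}

\begin{proof}
Take $v\in A^n$. Since $v^\dagger H_jv=0$, Lemma \ref{expand} with $G=v$ gives
\begin{equation}\label{linear}
P_{H_j,e}(x+v\pi)\equiv P_{H_j,e}(x)+r_{j,e}\pi,\qquad\text{where } r_{j,e}=T_ev^\dagger H_jx.
\end{equation}
Taking $x=0$ and $\pi=t$, we see that the nonconstant column $vt\in\Fp[t]^n$ lifts to a point of $X(\Fp[t])$. This proves (1).

Now let $x_1,\dots,x_n,z$ be indeterminates.
For (2), let $L_0$ be the algebraic closure of $\Fp(x)$, and for (3), let $L_0$ be its perfect closure.
Put $L=L_0(z)^\perf=\bigcup_aL_0(z^{1/p^a})$.
We claim that there is $\pi\in L$ with
\begin{equation}\label{system}
\pi\equiv z\qquad\text{and}\qquad r_{j,e}\pi\equiv-P_{H_j,e}(x)\quad\text{for all }j,e.
\end{equation}
The $\Fp$-span $V$ of the $r_{j,e}$ consists of linear combinations of the monomials $x_i^{p^l}$, $l\in\mathbb{Z}$, so $1\notin V$.
In case (2) we have $P_{H_j,e}(x)\in L_0=\wp(L_0)$. It is therefore enough to solve $\pi\equiv z$ together with $r\pi\equiv0$ for $r$ in a basis of $V$, and Lemma \ref{CFM} does this.
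In case (3) the rows $v^\dagger H_j$ are $F$-independent, so the rows $T_ev^\dagger H_j$ are $\Fp$-independent. Hence $1$ and the $r_{j,e}$ form an $\Fp$-independent family, and Lemma \ref{CFM} applies to \eqref{system} directly.

By Lemma \ref{basic}(3), $\pi\notin L_0$, so $\pi$ is transcendental over $L_0$.
Put $x'=x+v\pi$. Then $x'\notin L_0^n$, and the entries of $x'$ are algebraically independent over $\Fp$, because $\Fp(x',\pi)=\Fp(x,\pi)$ has transcendence degree $n+1$.
By \eqref{linear} and \eqref{system}, $x'$ lifts to a point of $X(L)$.
This point lies over the generic point of $\Aff^n$, so by Lemma \ref{integral} its image is the generic point of $X$.

In case (3), the point is defined over the rational function field
$$\Fp(x_1^{1/p^a},\dots,x_n^{1/p^a},z^{1/p^a})$$
for some $a$, so $X$ is unirational.
In case (2), it is defined over $L_1(z^{1/p^a})$ for some $a$ and some finite extension $L_1$ of $\Fbar(x)$, but not over $L_1$. Taking for $Y$ a variety with function field $L_1$, we see that $X$ is uniruled over $\Fbar$.
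\end{proof}

\section{Anisotropic Forms and Curves of Small Genus}

In this section $k$ is an algebraically closed field of characteristic $p$, and $K$ is the function field of a curve over $k$.
We write $\mathcal K$ for the quotient of the $A$-module $K$ by its submodule $k$.
For a place $\pp$ of $K$ over $k$, the pole order $\pol_\pp(y)=\max(0,-\ord_\pp y)$ is defined on $\mathcal K$. It satisfies the ultrametric inequality, and $\pol_\pp(\sigma y)=p\pol_\pp(y)$.

Given a nonconstant $K$-point of $X_N(\HH)$, we shall construct a nonzero pluricanonical form with too many zeros.
It is a Moore determinant, which here plays the part of a Wronskian.
Recall that elements $\eta_1,\dots,\eta_r$ of a field of characteristic $p$ are $\Fp$-independent if and only if $\det(\eta_i^{p^a})_{0\leq a<r,\,1\leq i\leq r}\neq0$ (see \cite[Section 1.3]{Gos96}).

\begin{lem}\label{module}
Let $x_1,\dots,x_n\in K$, not all in $k$, and let $M$ be the set of $y\in\mathcal K$ such that $fy\in Ax_1+\dots+Ax_n$ for some nonzero $f\in A$.
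\begin{enumerate}
\item $M$ is a free $A$-module of rank $r$, where $1\leq r\leq n$.
\item If $y_1,\dots,y_r\in K$ represent a basis of $M$, then $x=\xi+Gy$ for some $\xi\in k^n$ and some $n\times r$ matrix $G$ over $A$ of rank $r$.
\item Put $\kappa=1+p+\dots+p^{r-1}$, and let $z\in K\setminus K^p$. Then
$$\delta=\det\big((dy_i/dz)^{p^a}\big)_{0\leq a<r,\,1\leq i\leq r}\,(dz)^{\otimes\kappa}$$
is a nonzero element of $(\Omega^1_{K/k})^{\otimes\kappa}$. Up to a factor in $\Fp^\times$, it depends neither on $z$ nor on the basis.
\end{enumerate}
\end{lem}

\begin{proof}
Taking polar parts embeds $\mathcal K$ in a direct sum of $A$-modules of the form $k(\!(z)\!)/k[\![z]\!]$, one for each place.
Since $k$ is perfect, such a module is free on the elements $bz^{-l}$, where $b$ runs through an $\Fp$-basis of $k$ and $l$ runs through the positive integers prime to $p$.
As $A$ is a principal ideal domain, $\mathcal K$ is free.
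The $x_i$ lie in a finitely generated direct summand of $\mathcal K$, and this summand contains $M$.
Hence $M$ is free of finite rank, equal to the rank of $Ax_1+\dots+Ax_n$. This proves (1) and (2).

Suppose that $\sum a_i\,dy_i=0$ with $a_i\in\Fp$.
Then $\sum a_iy_i=u^p$ for some $u\in K$, and the class of $u$ lies in $M$ by the definition of $M$.
So $\sum a_iy_i\in\sigma M$, and all the $a_i$ vanish.
Therefore the $dy_i/dz$ are $\Fp$-independent, and $\delta\neq0$.
Independence of $z$ is the chain rule.
Another basis has the form $y'=By$ modulo constants, with $B\in\operatorname{GL}_r(A)$. Then $dy'=B(0)\,dy$, where $B(0)\in\operatorname{GL}_r(\Fp)$ is the constant term of $B$, so $\delta$ is multiplied by $\det B(0)$.
\end{proof}

Since $\delta$ does not depend on the basis, we may use a different basis at each place.

\begin{lem}\label{reduced}
For every place $\pp$ there is a basis $y_1,\dots,y_r$ of $M$ with the following property: if $f_1,\dots,f_r\in A$ and $f_i\neq0$, then $\pol_\pp(\sum_lf_ly_l)\geq\pol_\pp(y_i)$.
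\end{lem}

\begin{proof}
Choose a basis for which $\sum\pol_\pp(y_l)$ is minimal.
For each $l$ with $f_l\neq0$, let $a_l\sigma^{d_l}$ be the leading term of $f_l$.
Let $D$ be the maximum of the numbers $p^{d_l}\pol_\pp(y_l)$, and let $J$ be the set of indices at which it is attained. We have $D\geq\pol_\pp(y_i)$, and we may assume $D>0$.
Choose $h\in J$ with $d_h$ minimal.
The element $y'=\sum_{l\in J}a_l\sigma^{d_l-d_h}y_l$ can replace $y_h$ in the basis.
So $\pol_\pp(y')\geq\pol_\pp(y_h)$, that is, $\pol_\pp(\sigma^{d_h}y')\geq D$.
The difference $\sum f_ly_l-\sigma^{d_h}y'$ is a sum of terms of pole order less than $D$.
Hence $\pol_\pp(\sum f_ly_l)\geq D$.
\end{proof}

\begin{prop}\label{local}
Let $\HH$ be a Hermitian system in $n$ variables with no zero, and let $N\geq n+2$.
Suppose that $x\in K^n\setminus k^n$ lifts to a $K$-point of $X_N(\HH)$, and let $M$, $\kappa$ and $\delta$ be as in Lemma \ref{module}.
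If some element of $M$ has a pole at $\pp$, then
$$\ord_\pp\delta\geq p^N-p^{N-1}-2\kappa.$$
\end{prop}

\begin{proof}
We omit $\pp$ from the notation.
Let $y_1,\dots,y_r\in K$ represent a basis as in Lemma \ref{reduced}, numbered so that $\pol(y_1)$ is the largest of the pole orders. Then $\pol(y_1)\geq1$.
Write $x=\xi+Gy$ as in Lemma \ref{module}.
The first column of $G$ is nonzero, and it is not a zero of $\HH$.
So we can fix $j$ such that the Hermitian matrix $H=G^\dagger H_jG$ has a nonzero $(1,1)$ entry.
Put
$$\rho=(H^0+H^+)y,\qquad\tau=H^+y,\qquad\mu=\max_i\pol(\rho_i).$$
The $(1,1)$ entry of $H$ is a nonzero Laurent polynomial fixed by $*$, so the $(1,1)$ entry of $H^0+H^+$ is also nonzero.
Lemma \ref{reduced} gives $\pol(\rho_1)\geq\pol(y_1)$.
Thus $\mu\geq1$, and all the $y_i$ have pole order at most $\mu$. So do all the $\tau_i$, since $\tau=\rho-H^0y$.
Moreover, each $\tau_i$ is a $p$th power in $K$.

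Let $1\leq e\leq N$. We have $P_{H_j,e}(\xi+Gy)\equiv0$ and $P_{H_j,e}(\xi)\in k=\wp(k)$.
By Lemma \ref{expand}, Lemma \ref{basic}(1) and \eqref{defP}, there is $w_e\in K$ with
\begin{equation}\label{AS}
w_e^p-w_e=\sum_iy_i\rho_i^{p^e}+\sum_i\tau_iy_i^{p^e}+\sum_i\gamma_{e,i}y_i,
\end{equation}
where $\gamma_e=T_eG^\dagger H_j\xi\in k^r$.
The right-hand side has pole order at most $(p^e+1)\mu$. Hence $\pol(w_e)\leq(p^e+1)\mu/p\leq(p^{e-1}+1)\mu$.

Let $z\in K$ be a uniformizer at $\pp$, and put $\partial=z\,d/dz$ and $\eta_i=\partial y_i$.
The derivation $\partial$ satisfies $\ord(\partial u)\geq\ord(u)$ for all $u\in K$, and in particular $\ord(\eta_i)\geq-\mu$.
Applying it to \eqref{AS}, we get
$$S_e:=\sum_i\rho_i^{p^e}\eta_i=-\partial w_e-\sum_i\gamma_{e,i}\eta_i,\qquad\text{so}\qquad\ord(S_e)\geq-(p^{e-1}+1)\mu.$$
For $0\leq a<r$, take $e=N-a$ and raise to the power $p^a$. This gives
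\begin{equation}\label{rows}
\ord\Big(\sum_i\rho_i^{p^N}\eta_i^{p^a}\Big)\geq-p^{N-1}\mu-p^a\mu.
\end{equation}

Let $\Delta$ be the determinant of the matrix $(\eta_i^{p^a})$, with rows indexed by $a$ and columns by $i$. Choose $h$ with $\ord(\rho_h)=-\mu$.
Replace column $h$ by the column of the sums in \eqref{rows}. The new determinant is $\rho_h^{p^N}\Delta$.
The other entries in row $a$ have order at least $-p^a\mu$, so every term of the new determinant has order at least $-p^{N-1}\mu-\kappa\mu$.
Therefore
$$\ord(\Delta)\geq(p^N-p^{N-1}-\kappa)\mu\geq p^N-p^{N-1}-\kappa,$$
where the second inequality uses $\kappa<p^n\leq p^N-p^{N-1}$.
Finally, $\delta=z^{-\kappa}\Delta\,(dz)^{\otimes\kappa}$ up to a constant factor, so $\ord\delta=\ord(\Delta)-\kappa$.
\end{proof}

\begin{thm}\label{genus}
Let $\HH$ be a Hermitian system in $n$ variables with no zero, let $g\geq0$ and $N\geq n+g+2$, and put $X=X_N(\HH)$.
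If $K$ has genus at most $g$, then $X(K)=X(k)$.
In particular, $X_k$ contains no curve of genus at most $g$.
\end{thm}

\begin{proof}
Let $(x,w)$ be a point of $X(K)\setminus X(k)$. The entries of $w$ are algebraic over $k(x)$, so $x\notin k^n$, and we may form $M$, $\kappa$ and $\delta$.
We have
$$p^N-p^{N-1}\geq p^{g+1}p^n\geq(2g+2)p^n>(2g+2)\kappa.$$
By Proposition \ref{local}, $\ord_\pp\delta>2g\kappa$ at every place where some element of $M$ has a pole. There is at least one such place, since $M\neq0$.
At all other places the $dy_i$ are regular, and so is $\delta$.
The divisor of $\delta$ therefore has degree greater than $2g\kappa$.
But this degree is $\kappa(2g_K-2)$, where $g_K\leq g$ is the genus of $K$. This is a contradiction.
\end{proof}

\begin{cor}\label{criterion}
Let $\HH$ be a Hermitian system in $n$ variables, and put $X=X_N(\HH)$ with $N\geq n+2$. The following are equivalent:
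\begin{enumerate}
\item $\HH$ has a zero.
\item $X_k$ is uniruled.
\item $X_k$ contains a rational curve.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{param} gives (1)$\Rightarrow$(2), the implication (2)$\Rightarrow$(3) is clear, and Theorem \ref{genus} with $g=0$ gives (3)$\Rightarrow$(1).
\end{proof}

\section{From Equations to Hermitian Forms}\label{sec:forms}

We now encode arbitrary equations over $F$ by Hermitian systems.
Two points need care: a solution must give a regular zero, and homogenizing must not create zeros at infinity.
Call a system of $\ell$ polynomial equations over $F$ \emph{transversal} if its Jacobian matrix has rank $\ell$ at every solution in $F$.

\begin{lem}\label{transversal}
Given a finite system of polynomial equations over $\Fp[T]$, one can compute finitely many transversal systems such that the given system is solvable in $F$ if and only if at least one of them is.
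\end{lem}

\begin{proof}
Let $x_1,\dots,x_s$ be the unknowns. Regarding $T$ as one more coordinate, we obtain a closed subset $Z$ of $\Aff^{s+1}$ over $\Fp$.
Call a set
$$\{f_1=\dots=f_\ell=0,\ h\neq0\},\qquad f_1,\dots,f_\ell,h\in\Fp[T,x],$$
a \emph{piece} if the Jacobian matrix of the $f_i$ with respect to $T,x_1,\dots,x_s$ has rank $\ell$ at all its points.
Since $\Fp$ is perfect, a nonempty reduced closed subscheme of $\Aff^{s+1}$ has a smooth point, and so has a nonempty open subset that is a piece.
By noetherian induction, $Z$ is a finite union of pieces.
Whether given polynomials present $Z$ in this way is a first-order statement about algebraically closed fields of characteristic $p$, and is therefore decidable. So a presentation can be found by search.

To each piece attach the system $f_1=\dots=f_\ell=x_0h-1=0$ over $F$, in the unknowns $x_0,\dots,x_s$.
It remains to check that this system is transversal.
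At a solution in $F$, differentiate the identities $f_i(T,x_1(T),\dots,x_s(T))=0$ with respect to $T$. This shows that the $T$-column of the Jacobian matrix of the $f_i$ is a linear combination of the other columns.
So those columns already have rank $\ell$.
The equation $x_0h=1$ raises the rank by one, since $h\neq 0$.
\end{proof}

Over $\mathbb{Q}$, R.~M.~Robinson showed how to avoid zeros at infinity by bounding the unknowns (see \cite[Section II.7]{Smo91}, and \cite{Poo09a} for other global fields).
We follow the same plan. The bounds come from traces of quaternions of norm one, a device we take from Poonen \cite{Poo09b}.

\begin{lem}\label{constants}
There are $c,\epsilon,\theta\in F^\times$ and a subring $\mathcal O$ of $F$ with the following properties.
\begin{enumerate}
\item $c$ is not a norm from $E$.
\item For every $u\in\mathcal O$ there are $a\in E$ and $b\in E^\times$ with $aa^*-cbb^*=1$ and $a+a^*=T+\epsilon u$.
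\item $\theta\notin\wp(F)$, and every element of $F$ has the form $u/(\wp(u')-\theta)$ with $u,u'\in\mathcal O$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Chebotarev density theorem, some place of $F$ is inert in $E$. A uniformizer $c$ at this place satisfies (1).
Then $D=E\oplus E\mathbf j$, with $\mathbf j^2=c$ and $\mathbf ja=a^*\mathbf j$, is a quaternion division algebra over $F$. The element $a+b\mathbf j$ has reduced trace $a+a^*$ and reduced norm $aa^*-cbb^*$.
Let $\Sigma$ be the finite set of places where $D$ is ramified, and let $\mathcal O$ be the ring of elements of $F$ that are integral at every place in $\Sigma$.

For $\pp\in\Sigma$, the algebra $E\otimes_FF_\pp$ lies in a division algebra, so it is a field. Thus the separable polynomial $Y^2-TY+1$ is irreducible over $F_\pp$.
By Krasner's lemma, if $\epsilon\neq0$ vanishes to a high enough order at all $\pp\in\Sigma$, then $q_u=Y^2-(T+\epsilon u)Y+1$ is separable and irreducible over these $F_\pp$ for every $u\in\mathcal O$.
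A quadratic extension of $F$ that has local degree $2$ at every place in $\Sigma$ splits $D$, by the Albert--Brauer--Hasse--Noether theorem \cite[Section 32]{Rei75}, and so embeds in $D$.
Hence $q_u$ has a root $a+b\mathbf j\in D\setminus F$, and this root has reduced norm $1$ and reduced trace $T+\epsilon u$.
If $b=0$, then $a\neq a^*$, and we replace the root by its conjugate
$$(1+\mathbf j)a(1+\mathbf j)^{-1}=\frac{a-ca^*}{1-c}+\frac{a^*-a}{1-c}\,\mathbf j.$$
This proves (2).

Choose $\theta$ with a zero at every place in $\Sigma$ and a simple pole at some other place. Then $\theta\notin\wp(F)$.
By Hensel's lemma, $\wp(Y)-\theta$ has an integral root in $F_\pp$ for each $\pp\in\Sigma$.
Given $x\in F$, weak approximation provides $u'\in\mathcal O$ so close to these roots that $u=x(\wp(u')-\theta)$ lies in $\mathcal O$. This proves (3).
\end{proof}

The elements $c$, $\epsilon$ and $\theta$ depend only on $p$, and we fix them.

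\begin{prop}\label{encode}
Given a transversal system of equations over $F$, one can compute a Hermitian system $\HH$ that has a regular zero if the equations are solvable in $F$, and has no zero otherwise.
\end{prop}

\begin{proof}
First substitute $u_i/(\wp(u_i')-\theta)$ for each unknown $x_i$, and clear the denominators, which vanish nowhere on $F$.
At a solution, the Jacobian matrix with respect to the $u_i$ is the old one with its rows and columns multiplied by nonzero scalars. So the new system is transversal.
By Lemma \ref{constants}(3), it is solvable in $\mathcal O$ if the old system is solvable in $F$, and it has no solution in $F$ otherwise.
These properties are preserved when we replace a product of two unknowns inside a monomial by a new unknown, and add the equation defining that unknown.
We may therefore assume that they hold for a system
$$Q_\nu=\sum_{0\leq i\leq l\leq s}q_{\nu,i,l}\,u_iu_l=0,\qquad1\leq\nu\leq\ell,$$
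in unknowns $u_1,\dots,u_s$, where $s\geq1$, $q_{\nu,i,l}\in F$, and $u_0$ stands for $1$.

Consider $E^{4s+1}$ with coordinates $u_0,a_1,\dots,a_{2s},b_1,\dots,b_{2s}$. On this space define the linear forms
$$u_i=\epsilon^{-1}(a_i+a_{s+i}-Tu_0),\qquad1\leq i\leq s,$$
and the Hermitian forms
\begin{align*}
&a_ia_i^*-cb_ib_i^*-u_0u_0^*, && 1\leq i\leq2s,\tag{I}\\
&\Tr\big((\sigma-\sigma^{-1})u_iu_0^*\big), && 1\leq i\leq s,\tag{II}\\
&T^{-1}\sum_{i\leq l}q_{\nu,i,l}\Tr(\sigma u_iu_l^*), && 1\leq\nu\leq\ell.\tag{III}
\end{align*}
Here all products are taken in the field $E$.
When $u_0=1$, the form (II) equals $(\sigma-\sigma^{-1})(u_i-u_i^*)$, so it vanishes exactly when $u_i\in F$.
When $u_0=1$ and all the $u_i$ lie in $F$, the form (III) equals $Q_\nu(u_1,\dots,u_s)$.

Suppose that these forms have a common nontrivial zero.
If $u_0=0$ there, then (I) forces all the $a_i$ and $b_i$ to vanish, because $c$ is not a norm.
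So we may scale the zero to have $u_0=1$, and then $(u_1,\dots,u_s)$ is a solution of the $Q_\nu$ in $F$.

Conversely, let $(u_1,\dots,u_s)\in\mathcal O^s$ be a solution.
For $1\leq i\leq s$ choose $a_i$ and $b_i$ for $u_i$ as in Lemma \ref{constants}(2), and put $a_{s+i}=a_i^*$, $b_{s+i}=b_i$ and $u_0=1$.
This defines a common zero $v$.
Let $H_1,\dots,H_m$, where $m=3s+\ell$, be the matrices of the forms, and view the forms as a polynomial map $E^{4s+1}\to F^m$ of $F$-vector spaces.
Its differential at $v$ is $\xi\mapsto(\Tr(\xi^\dagger H_jv))_j$. To show that the $H_jv$ are $F$-independent, it is enough to show that this differential is onto.

Keep $u_0=1$. By varying the $a_i$ we can vary $(u_1,\dots,u_s)$ arbitrarily in $E^s$.
The forms (II) define an $F$-linear surjection $E^s\to F^s$ with kernel $F^s$. On this kernel, the differential of the forms (III) is the Jacobian matrix of the $Q_\nu$, which has rank $\ell$.
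So the differentials of (II) and (III) can be given any values.
Varying $b_i$ by $\beta\in E$ affects only the $i$th form in (I), and changes its differential by $-c\Tr(b_i^*\beta)$. This takes every value in $F$, since $b_i\neq0$.
The differential is therefore onto.

To obtain $\HH$, multiply each $H_j$ by an element $ff^*\in F^\times$, where $f\in A$ is a common denominator of its entries, and pass to a maximal $F$-independent subsequence.
This does not change the set of zeros.
If the equations are solvable, then nothing is discarded, because the $H_jv$ are $F$-independent, and $v$ is a regular zero of $\HH$.
\end{proof}

\section{Undecidability}\label{sec:undec}

\begin{thm}[{\cite{Phe91} for odd $p$, \cite{Vid94} for $p=2$}]\label{PV}
No algorithm decides whether a finite system of polynomial equations with coefficients in $\Fp[T]$ has a solution in $\Fp(T)$.
\end{thm}

\begin{thm}\label{main}
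There is an algorithm which, given an integer $g\geq0$ and a finite system of polynomial equations over $\Fp[T]$, produces a finite list of smooth, geometrically integral affine varieties of positive dimension over $\Fp$ with the following properties.
\begin{enumerate}
\item If the system is solvable in $\Fp(T)$, then some $X$ in the list is unirational over $\Fp$ and admits a nonconstant morphism $\Aff^1\to X$ over $\Fp$.
\item If it is not, then every $X$ in the list satisfies $X(K)=X(k)$ whenever $K$ is the function field of a curve of genus at most $g$ over an algebraically closed field $k$ of characteristic $p$.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Lemma \ref{transversal}, and then apply Proposition \ref{encode} to each of the resulting systems.
For each Hermitian system $\HH$ so obtained, in $n$ variables say, put $X_{n+g+2}(\HH)$ in the list.
These varieties are geometrically integral by Lemma \ref{integral}.
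If the given system is solvable, then some $\HH$ has a regular zero, and (1) follows from Theorem \ref{param}.
Otherwise no $\HH$ has a zero, and (2) follows from Theorem \ref{genus}.
\end{proof}

\begin{cor}\label{birational}
Let $k$ be an algebraically closed field of characteristic $p$, and let $g\geq0$.
For each of the following properties, there is no algorithm that takes the equations of a smooth, geometrically integral affine variety $X$ over $\Fp$ and decides whether $X_k$ has that property:
\begin{itemize}
\item[a.] $X_k$ is unirational.
\item[b.] $X_k$ is uniruled.
\item[c.] $X_k$ contains a rational curve.
\item[d.] $X_k$ contains a curve of genus at most $g$.
\end{itemize}
The first two properties are also undecidable for geometrically integral projective hypersurfaces over $\Fp$.
\end{cor}

\begin{proof}
In positive dimension, each property implies the next.
In case (1) of Theorem \ref{main}, some variety in the list has all four properties. In case (2), no variety in the list has any of them.
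An algorithm for any one property would therefore contradict Theorem \ref{PV}.
The first two properties are birational invariants. The function field of $X_N(\HH)$ is an explicit finite separable extension of $\Fp(x_1,\dots,x_n)$, so by computing a primitive element and its minimal polynomial we obtain a projective hypersurface birational to $X_N(\HH)$.
\end{proof}

\begin{cor}\label{geometric}
Let $k$ be any field of characteristic $p$, and let $K$ be a finitely generated extension of $k$ of positive transcendence degree.
No algorithm decides whether a finite system of polynomial equations with coefficients in $\Fp$ has a solution in $K$ whose first coordinate is transcendental over $k$.
\end{cor}

\begin{proof}
Let $t_1,\dots,t_d$ be a transcendence basis of $K$ over $k$.
Inside an algebraic closure of $K$, let $k_i$ be the algebraic closure of $k(t_l:l\neq i)$.
Each compositum $Kk_i$ is the function field of a curve over $k_i$. Let $g$ be the largest of their genera, and apply Theorem \ref{main} with this fixed $g$.

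In case (1), some $X$ in the list has a point over $\Fp[t_1]\subseteq K$ with a coordinate transcendental over $k$.
In case (2), every coordinate of every $K$-point of every $X$ in the list lies in all the $k_i$.
Such a coordinate is algebraic over $k$, since otherwise it could replace some $t_i$ in the transcendence basis.
An algorithm as in the statement, applied to each $X$ with each of its coordinates placed first, would thus contradict Theorem \ref{PV}.
\end{proof}

\begin{rem}
If $K$ is an infinite finitely generated field of characteristic $p$, with constant field $\mathbb{F}_q$, then $x\in K$ is transcendental over $\Fp$ if and only if $(x^q-x)y=1$ has a solution.
So by Corollary \ref{geometric}, the existential theory of $K$ in the language of rings, with no parameters, is undecidable.
\end{rem}

\begin{rem}
For a given $d$, one can decide whether an affine variety has a nonconstant $\Fbar(t)$-point whose coordinates have degree at most $d$, since this is a first-order statement about $\Fbar$.
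By Theorems \ref{PV} and \ref{main}, the least such $d$ for a unirational variety of positive dimension is therefore not bounded by any computable function of its equations.
\end{rem}

\begin{rem}
The dimension is part of the input in Corollary \ref{birational}, and the projective hypersurfaces there may be singular.
Resolution of singularities for the varieties $X_N(\HH)$ would extend the statements on unirationality and uniruledness to smooth projective varieties. We do not prove this extension.
\end{rem}

\section{Where the genus bound fails}

The proof of Proposition \ref{local} uses several consecutive values of $e$.
The following example shows that Theorem \ref{genus} becomes false if only the odd values are kept, however many of them there are.

Let $p$ be odd and $c\in\Fp^\times$, and let $\HH$ consist of the single matrix $\operatorname{diag}(1,-c)$.
Then $X_N(\HH)$ is the surface
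\begin{equation}\label{surface}
w_e^p-w_e=x^{1+p^e}-cy^{1+p^e},\qquad1\leq e\leq N.
\end{equation}

\begin{claim}
If $c$ is a square in $\Fp$, then this surface is unirational for every $N$.
If $c$ is not a square and $N\geq4$, then it contains no curve of genus at most $N-4$ over $\Fbar$.
\end{claim}

\begin{proof}
If $c=b^2$ with $b\in\Fp$, then $(b,1)$ is a regular zero of $\HH$, and Theorem \ref{param} applies.
Suppose that $c$ is not a square. A zero of $\HH$ could be scaled to a pair of coprime polynomials $f,h\in A$ with $ff^*=chh^*$.
Evaluating at $\sigma=1$ gives $f(1)^2=ch(1)^2$, so $f(1)=h(1)=0$, which is impossible.
Hence Theorem \ref{genus} applies.
\end{proof}

\begin{claim}
For every $c$ and $N$, the surface defined by the equations \eqref{surface} with odd $e$ contains a line over $\mathbb{F}_{p^2}$.
\end{claim}

\begin{proof}
Choose $\lambda\in\mathbb{F}_{p^2}$ of norm $\lambda^{1+p}=c$.
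For odd $e$ we have $\lambda^{1+p^e}=c$, so the line given by $x=\lambda y$ and $w_e=0$ lies on the surface.
\end{proof}

\begin{thebibliography}{CFM23}

\bibitem[CFM23]{CFM23}
A.~Chapman, M.~Florence and K.~McKinnie,
\emph{Common splitting fields of symbol algebras},
Manuscripta Math. 171 (2023); arXiv preprint, December 2020.

\bibitem[Chu25]{Chu25}
B.~Church,
\emph{Obstructions to unirationality for product-quotient surfaces over $\Fbar$},
arXiv:2508.14876.

\bibitem[ES17]{ES17}
K.~Eisentr\"ager and A.~Shlapentokh,
\emph{Hilbert's Tenth Problem over function fields of positive characteristic not containing the algebraic closure of a finite field},
J. Eur. Math. Soc. 19 (2017), 2103--2138.

\bibitem[Ex26]{Ex26}
\emph{Existential definability in $\Fp(t)$},
preprint, arXiv:2612.11560.

\bibitem[GV92]{GV92}
G.~van der Geer and M.~van der Vlugt,
\emph{Reed--Muller codes and supersingular curves. I},
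Compositio Math. 84 (1992), 333--367.

\bibitem[Gos96]{Gos96}
D.~Goss,
\emph{Basic Structures of Function Field Arithmetic},
Springer, 1996.

\bibitem[Kol96]{Kol96}
J.~Koll\'ar,
\emph{Rational Curves on Algebraic Varieties},
Springer, 1996.

\bibitem[Ore33]{Ore33}
O.~Ore,
\emph{On a special class of polynomials},
Trans. Amer. Math. Soc. 35 (1933), 559--584.

\bibitem[Phe91]{Phe91}
T.~Pheidas,
\emph{Hilbert's tenth problem for fields of rational functions over finite fields},
Invent. Math. 103 (1991), 1--8.

\bibitem[PZ99]{PZ99}
T.~Pheidas and K.~Zahidi,
\emph{Undecidable existential theories of polynomial rings and function fields},
Comm. Algebra 27 (1999), 4993--5010.

\bibitem[PZ00]{PZ00}
T.~Pheidas and K.~Zahidi,
\emph{Undecidability of existential theories of rings and fields: a survey},
Contemp. Math. 270, Amer. Math. Soc., 2000, 49--105.

\bibitem[Poo09a]{Poo09a}
B.~Poonen,
\emph{Existence of rational points on smooth projective varieties},
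J. Eur. Math. Soc. 11 (2009), 529--543.

\bibitem[Poo09b]{Poo09b}
B.~Poonen,
\emph{Characterizing integers among rational numbers with a universal-existential formula},
Amer. J. Math. 131 (2009), 675--682.

\bibitem[Rei75]{Rei75}
I.~Reiner,
\emph{Maximal Orders},
Academic Press, 1975.

\bibitem[Shi74]{Shi74}
T.~Shioda,
\emph{An example of unirational surfaces in characteristic $p$},
Math. Ann. 211 (1974), 233--236.

\bibitem[Shi77]{Shi77}
T.~Shioda,
\emph{Some results on unirationality of algebraic surfaces},
Math. Ann. 230 (1977), 153--168.

\bibitem[Smo91]{Smo91}
C.~Smory\'nski,
\emph{Logical Number Theory I},
Springer, 1991.

\bibitem[Tyr19]{Tyr19}
B.~Tyrrell,
\emph{A note on Hilbert's ``geometric'' tenth problem},
arXiv:1909.09537.

\bibitem[Vid94]{Vid94}
C.~R.~Videla,
\emph{Hilbert's tenth problem for rational function fields in characteristic $2$},
Proc. Amer. Math. Soc. 120 (1994), 249--253.

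\end{thebibliography}

\end{document}
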